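# The inviscid limit of the free-surface Navier–Stokes equations for $H^s$ data, $s>5/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masmoudi and Rousset proved that the three-dimensional free-surface Navier–Stokes equations can be solved on a time interval independent of the viscosity $\varepsilon$. Besides the Taylor sign condition, they require six conormal derivatives, several further bounds and a compatibility condition. We prove uniform existence, a uniform Lipschitz bound and convergence to the Euler flow at rate $\varepsilon^{1/2}$ for all data in $H^s\times H^s$, $s>5/2$, that satisfy the Taylor sign condition. This is the regularity threshold of the Euler theory. Our class of data also contains that of Masmoudi and Rousset, and on the conormal scale four derivatives suffice.

## 1. Introduction

### 1.1 The problem

Let $g>0$ and $\Omega_t=\{(y,x_3):y\in\mathbb R^2,\ x_3<h(t,y)\}$. We study

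$$\begin{aligned}&\partial_tu+u\cdot\nabla u+\nabla p=\varepsilon\Delta u,\quad \operatorname{div}u=0&&\text{in }\Omega_t,\\ &\partial_th=u\cdot N,\quad (p-2\varepsilon Su)N=ghN&&\text{on }\partial\Omega_t,\end{aligned}\tag{1.1}$$

where $N=(-\nabla h,1)$ and $Su$ is the symmetric gradient. The case $\varepsilon=0$ is the free-surface Euler system.

As in [MR], we map $\mathcal S=\mathbb R^2\times(-\infty,0)$ onto $\Omega_t$ by

$$\Phi(y,z)=(y,\varphi),\qquad \varphi=Az+\psi,\qquad \psi=\chi(zD_y)h .$$

Here $\chi\in C_c^\infty$ is even and equals $1$ on the unit ball, and the constant $A$ is so large that $J=\partial_z\varphi>0$. Put $v=u\circ\Phi$, $q=p\circ\Phi$ and $\Gamma=\{z=0\}$. A superscript $\varphi$ denotes a pulled-back operator. The Euler pressure $q^E$ and the Taylor coefficient $a$ are defined by

$$\Delta^\varphi q^E=-\operatorname{tr}(\nabla^\varphi v)^2,\qquad q^E|_\Gamma=gh,\qquad \nabla q^E\in L^2,\qquad a=g-\partial_3^\varphi q^E|_\Gamma .$$

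We write $|\cdot|_r$ for the norm of $H^r=H^r(\mathbb R^2)$ and $\|\cdot\|_r$ for the norm of $L^2_zH^r$, which counts **tangential derivatives only**. Also $\|\cdot\|=\|\cdot\|_0$, and the subscript $\infty$ denotes a supremum norm. The conormal spaces $H^m_{co}$ and $W^{1,\infty}_{co}$ are generated by $\partial_{y_1},\partial_{y_2},\frac z{1-z}\partial_z$.

### 1.2 Previous results

**Theorem A** (Masmoudi–Rousset [MR, Theorem 1.1]). *Let $m\ge6$ and $0<\varepsilon\le1$. Consider divergence-free data with $J\ge1$ and $a\ge1/R$ that satisfy the compatibility condition $N\times (S^\varphi v_0)N=0$ on $\Gamma$ and*

$$|h_0|_m+\sqrt\varepsilon|h_0|_{m+\frac12}+\|v_0\|_{H^m_{co}}+\|\partial_zv_0\|_{H^{m-1}_{co}}+\|\partial_zv_0\|_{W^{1,\infty}_{co}}+\sqrt\varepsilon\|\partial_z^2v_0\|_\infty\le R.\tag{1.2}$$

*Then (1.1) has a unique solution on an interval independent of $\varepsilon$. The norms in (1.2) stay uniformly bounded, except that the fourth is replaced by the norm of $\partial_zv$ in $L^\infty_tH^{m-2}_{co}\cap L^4_tH^{m-1}_{co}$. Moreover $\sqrt\varepsilon\nabla^2v$ is bounded in $L^2_tH^{m-2}_{co}$.*

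They deduce the inviscid limit by compactness. Later work added surface tension ([EL], and [WX] with $m\ge13$), compressibility [MWX], and convergence rates ([Wu], with $m\ge6$ and bounds on time derivatives). To my knowledge, Theorem A still has the weakest regularity hypotheses for this free-boundary problem.

For a *fixed flat* boundary with the Navier condition, the number of conormal derivatives was lowered to four or five in [AK], and to three in $L^p$-based spaces in [Ay]. The free-boundary *Euler* equations are well posed in $H^s$ for $s>5/2$ [WZZZ, IPTT]. We close this gap between the viscous and inviscid theories.

### 1.3 The new result

Fix $s>5/2$ and set

$$\delta=\min\{\tfrac12,\tfrac13(s-\tfrac52)\},\quad \sigma=s-1,\quad \tau=\sigma-\delta,\quad \nu=s-\tfrac32,\quad \rho=\begin{cases}\delta,&s<4,\\1,&s\ge4.\end{cases}\tag{1.3}$$

Let $\eta=\eta(s)>0$ be the small number fixed in Lemma 7, and let $K=(\sigma+\eta)/\rho$. Let $\Pi_k$, $k\ge0$, be the Littlewood–Paley blocks on $\mathbb R^3$, and let $z_-=\max(-z,0)$. For $f$ on $\mathcal S$, extended by zero, define

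$$\Lambda_k(z)=\min\{2^{k\sigma},\,2^{-k\eta}(1+2^kz_-)^K\},\qquad \|f\|_X^2=\|f\|^2+\sum_k\|\Lambda_k\Pi_kf\|^2_{L^2(\mathbb R^3)}.\tag{1.4}$$

This norm measures $H^\sigma$ regularity at frequency $2^k$ in full only at depth $|z|\gtrsim2^{-k(1-\rho)}$, so it tolerates boundary layers. Put

$$\|f\|_{\mathcal A}=\|f\|_\infty+\|f\|_\tau+\|f\|_X,\qquad \mathcal N(v,h)=|h|_s+\|v\|_s+\|\nabla v\|_{\mathcal A}.$$

None of these norms depends on $\varepsilon$. By a *solution* on $[0,T]$ we mean a solution of (1.1) with $\sup_t\mathcal N<\infty$, $\inf J>0$ and $\partial_tv,\nabla q\in L^2_tL^2$. If $\varepsilon>0$ we also require $\|\nabla^2v\|_\nu\in L^2(0,T)$.

**Theorem 1.** *Let $s>5/2$ and $R\ge\max(1,A)$. There are $T,C>0$, depending only on $s,g,R$, with the following properties.*

*(i) For every $\varepsilon\in[0,1]$ and all data with*

$$\operatorname{div}^\varphi v_0=0,\qquad \mathcal N(v_0,h_0)\le R,\qquad J\ge1/R,\qquad a\ge1/R,\tag{1.5}$$

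*there is a unique solution on $[0,T]$. It satisfies $J,a\ge1/C$ and*

$$\sup_{[0,T]}\mathcal N(v,h)+\varepsilon\int_0^T\|\nabla^2v\|_\nu^2\,dt\le C.\tag{1.6}$$

*(ii) Let $(v^\varepsilon,h^\varepsilon)$ and $(v,h)$ be solutions with viscosities $\varepsilon$ and $0$ whose data satisfy (1.5). Then*

$$\sup_{[0,T]}\big(\|v^\varepsilon-v\|+|h^\varepsilon-h|_0\big)\le C\big(\|v^\varepsilon_0-v_0\|+|h_0^\varepsilon-h_0|_0+\sqrt\varepsilon\big).\tag{1.7}$$

**Corollary 2.** *Theorem 1 applies to divergence-free data with $\inf a>0$ in either of the following classes, with no compatibility condition:*

*(a) $h_0\in H^s(\mathbb R^2)$ and $u_0\in H^s(\Omega_0)$, for any real $s>5/2$;*

*(b) $h_0\in H^m$, $v_0\in H^m_{co}$ and $\partial_zv_0\in H^{m-1}_{co}\cap L^\infty$, for any integer $m=s\ge4$.*

Class (b) contains the data of Theorem A and drops the second, fifth and sixth terms of (1.2), apart from boundedness of $\partial_zv_0$. We propagate the norm (1.6), not the norms of Theorem A. If the data converge, interpolating (1.7) with (1.6) gives $v^\varepsilon\to v$ in $L^\infty$ and $h^\varepsilon\to h$ in $H^{s'}$ for all $s'<s$.

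The range in (a) is optimal for (1.6), since $H^{5/2}$ fields need not be Lipschitz. The Euler equations are also ill posed in $H^{5/2}(\mathbb R^3)$ [BL].

### 1.4 Method

From [MR] we take the coordinates, the splitting of the pressure, and the use of both the tangential stress and the vorticity. We use Alinhac's good unknown [Al], but only for the pressure. Requiring only boundedness of the normal derivative is in the spirit of [AK]. The weights $\Lambda_k$ are of Bony's 2-microlocal type, and Section 6 is inspired by the distance functional of [IPTT].

Three further points make the low regularity possible.

1. The top-order energy estimate needs only $\tau<s-1$ tangential derivatives of $\partial_zv$.
2. That norm can be bounded pointwise in time by an elementary weighted energy estimate, which replaces the microlocal symmetrizer of [MR].
3. The Taylor coefficient can be replaced by its average over the boundary layer. This removes the need for pointwise bounds on $\partial_z^2v$.

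Theorem A is used only to obtain local solutions for smooth data at fixed $\varepsilon$. We also use standard Littlewood–Paley and Moser estimates [BCD], linear $L^2$ parabolic theory, and Korn's inequality $\|\nabla u\|\le C(\|Su\|+\|u\|)$ below a Lipschitz graph, with $C$ depending only on the Lipschitz constant [Ni].

## 2. Tools

Let $\Delta_j$, $j\ge0$, be the Littlewood–Paley blocks in $y$, and let $S_j=\sum_{k\le j}\Delta_k$. We always write $f_j=\Delta_jf$ and $\lambda=2^j$. The operators $\tilde\Delta_j$ and $\tilde\Pi_k$ are the sums of the blocks within distance $4$. The symbol $c_j$ denotes a sequence, possibly time dependent, with $\sum c_j^2\le1$. The space $C^1$ means bounded Lipschitz functions. We often use the trace inequality

$$\sup_z|f(z)|^2_{(r+r')/2}\le2\|f\|_r\|\partial_zf\|_{r'}.\tag{2.1}$$

**Lemma 3.** *Let $r>0$ and $0<\alpha,\beta\le1$. On $\mathbb R^2$,*

$$|[\Delta_j,b]f|_0\lesssim\lambda^{-1}|\nabla S_{(j-4)_+}b|_\infty|\tilde\Delta_jf|_0+\sum_{k>(j-4)_+}|\Delta_kb|_0|S_{k+6}f|_\infty,\tag{2.2}$$

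$$|[\Delta_j,b]f|_0\lesssim c_j\lambda^{-r}\big(|b|_{C^\alpha}|f|_{r-\alpha}+|\nabla b|_{r-1}|f|_\infty\big),\tag{2.3}$$

$$|[\Delta_j,b]f|_0\lesssim c_j\lambda^{-r}|\nabla b|_{r'-1}|f|_{r-\alpha}\quad\text{if }r'\ge r,\ r'>1+\alpha.\tag{2.4}$$

*For $j\ge10$ and $r>1$,*

$$|\Delta_j(bf)-bf_j-b_jf|_0\lesssim c_j\lambda^{-r}\big(|b|_{C^\alpha}|f|_{r-\alpha}+|f|_{C^\beta}|b|_{r-\beta}\big).\tag{2.5}$$

*Proof.* Write $b=b'+b''$ with $b'=S_{(j-4)_+}b$. The mean value theorem, applied under the kernel of $\Delta_j$, bounds $[\Delta_j,b']f=[\Delta_j,b']\tilde\Delta_jf$. Estimating the two terms of $[\Delta_j,b'']f$ separately then gives (2.2), and (2.3) follows. For (2.4), use $|S_{k+6}f|_\infty\lesssim2^{k(r'-r)}|f|_{r-\alpha}$. The expression in (2.5) equals
$$[\Delta_j,b']f+[\Delta_j,f']b+\Delta_j(b''f'')-b''f_j-f''b_j,$$
and $|b''|_\infty\lesssim\lambda^{-\alpha}|b|_{C^\alpha}$, $|f''|_\infty\lesssim\lambda^{-\beta}|f|_{C^\beta}$. ∎

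We apply these bounds for each $z$ and then integrate in $z$. For $j\ge10$, low frequencies of $f$ enter (2.3) only through $|f|_\infty$.

The weights satisfy

$$\begin{gathered}\Lambda_k(z)\le(1+2^k|z-z'|)^K\Lambda_k(z'),\qquad \Lambda_k\lesssim2^{-k\eta}\ \text{ for }z\ge-2^{1-k},\\ \Lambda_k\lesssim2^{(k-l)\sigma}\Lambda_l\ \text{ for }z\le-2^{-k},\ l\ge k-4.\end{gathered}\tag{2.6}$$

By the first property, convolution with a Schwartz kernel at scale $2^{-k}$ is bounded on $L^2(\Lambda_k^2\,dx)$. By the second, any $L^2$-bounded extension of $f$ may then be used in (1.4). We extend functions evenly when we need their gradients.

Let $f''=\sum_{l>k-4}\Pi_lf$ with $k\ge10$. Treating $z\le-2^{-k}$ and $z\ge-2^{-k}$ separately, we get from (2.6)

$$\|\Lambda_k\tilde\Pi_kf\|+\|\Lambda_kf''\|\lesssim c_k\|f\|_X,\qquad 2^k\|\Lambda_kf''\|\lesssim c_k\|\nabla f\|_X.\tag{2.7}$$

**Lemma 4.** *(a) $H^\sigma(\mathcal S)\subset\mathcal A$, and $H^n_{co}\subset X$ for integers $n\ge\sigma/\rho$.*

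*(b) The spaces $\mathcal A$ and $\{f\in L^\infty:\nabla f\in X\}$ are normed algebras.*

*(c) For $k\ge10$ and $0<\alpha\le1$,*
$$\|\Lambda_k[\Pi_k,b]\nabla f\|+\|\Lambda_k[\nabla\Pi_k,b]f\|\lesssim2^{k(1-\alpha)}\|b\|_{C^\alpha}\|\Lambda_k\tilde\Pi_kf\|+c_k\|\nabla b\|_X\|f\|_\infty .$$

*Proof.* (a) The first inclusion follows from $\sigma>3/2$ and $\Lambda_k\le2^{k\sigma}$. For the second we may therefore assume that $f$ vanishes for $z<-2$. The zero extension of $z^lf$ then lies in $H^l(\mathbb R^3)$ for $l\le n$. Commuting powers of $z$ with $\Pi_k$ gives
$$\|(2^kz)^n\Pi_kf\|\lesssim\sum_{l\le n}2^{kl}\|\tilde\Pi_k(z^lf)\|,$$
which is square summable in $k$. Since $\Lambda_k\le(1+2^kz_-)^{\sigma/\rho}$, this proves the inclusion.

(b) Use $\Pi_k(bf)=\Pi_k(b''f+(b-b'')f'')$, (2.7) and Moser's inequality.

(c) For the low-frequency part $b-b''$, use the mean value theorem as before. For $b''$, write $b''\nabla f=\nabla(b''f)-f\nabla b''$ and bound each term by (2.7). ∎

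*Proof of Corollary 2.* In case (a), $\nabla\psi\in H^{s-1/2}(\mathcal S)$, so the chain rule gives $v_0\in H^s(\mathcal S)$. In case (b), $\sigma/\rho=m-1$ and $\nabla v_0\in H^{m-1}_{co}\cap L^\infty$, by (2.1). In both cases Lemma 4(a) bounds $\mathcal N(v_0,h_0)$. ∎

## 3. Estimates at a fixed time

In this section we consider a solution at a time when $\mathcal N\le M$ and $J\ge1/(2R)$. From now on, $\lesssim$, $O(\cdot)$ and $C$ allow dependence on $s,g,R,M$. The symbol $\lesssim_h$ allows dependence only on $s,g,R$ and a bound for $|h|_s$. Membership in a function space is always understood with a bound $\lesssim1$.

Set $\gamma=\frac12+\delta$ and $\mu=\nu-\frac\delta2$. Then

$$\tau>\tfrac32,\qquad \nu\le\tau,\qquad \tau+\gamma=s-\tfrac12,\qquad \mu=\tau-\tfrac12+\tfrac\delta2>1+\rho,\qquad \mu+1\ge\sigma .$$

### 3.1 Geometry and transport

Extend $N$ as $(-\nabla_y\varphi,1)$. Put $B=(\nabla\Phi)^{-1}$, $P=JB$ and $E=JBB^T$. The matrix $P$ is affine in $\nabla\psi$, and

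$$\nabla^\varphi=B^T\nabla=(\nabla_y,0)+J^{-1}N\partial_z,\quad J\operatorname{div}^\varphi F=\operatorname{div}(PF)=P:\nabla F,\quad J\Delta^\varphi=\operatorname{div}(E\nabla).$$

Write $v=(v_y,v_3)$ and $V=v|_\Gamma$. The material derivative is

$$D_t=\partial_t+U\cdot\nabla,\qquad U=(v_y,W),\qquad W=J^{-1}(v\cdot N-\partial_t\psi),\qquad W|_\Gamma=0 .$$

With $\langle f,f'\rangle=\int_{\mathcal S}Jff'$ and $\|f\|_J^2=\langle f,f\rangle$, we have $\frac d{dt}\|f\|_J^2=2\langle D_tf,f\rangle$.

The letter $L$ denotes any tensor that is a smooth function of $\nabla\psi$ on $\{J>0\}$, such as $J^{\pm1},N,B,E$. For $j\ge1$, $\psi_j$ vanishes when $|z|\ge C/\lambda$. Also $\partial_z$ acts on $\psi$ like a tangential derivative, and $z\nabla$ acts like an operator of order zero. With Moser's inequality this gives, with bounds $\lesssim_h1$ and for every $n$,

$$\begin{gathered}L-L(0)\in H^{s-1/2}(\mathcal S)\subset L^\infty_zH^\sigma\cap C^\gamma\cap\mathcal A,\qquad z\nabla L\in L^\infty_zH^\sigma,\\ \nabla L\in L^2_zH^\nu\cap L^\infty_zH^{s-2}\cap H^n_{co},\qquad |\nabla L|\lesssim_h|z|^{-1/2}.\end{gathered}\tag{3.1}$$

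In particular $L(z)$ is a multiplier of $H^r$ for $|r|\le\sigma$. By (2.1),

$$\|\nabla_yv\|_\infty+\|\nabla_yv\|_{L^\infty_zH^\mu}\le C(s)\|v\|_s^{1/2}\|\nabla v\|_\tau^{1/2}.\tag{3.2}$$

Modulo terms $L\nabla_yF$, the divergence and curl of a field $F$ are $J^{-1}N\cdot\partial_zF$ and $J^{-1}N\times\partial_zF$. Put $\omega=\operatorname{curl}^\varphi v$ and $\Theta=2|N|^{-2}N\times(S^\varphi v)N$. Then

$$\partial_zF=L\operatorname{curl}^\varphi F+L\operatorname{div}^\varphi F+L\nabla_yF,\qquad \Theta=\omega+L\nabla_yv .\tag{3.3}$$

If $\varepsilon>0$, then $\Theta|_\Gamma=0$, and hence $\nabla v=L\nabla_yv$ on $\Gamma$. Finally, (2.3) gives

$$\|[\Delta_j,L]\nabla v\|+\|\operatorname{div}^\varphi v_j\|\lesssim c_j\lambda^{\frac12-s}.\tag{3.4}$$

**Lemma 5.** $\|\nabla v\|_{\mathcal A}\lesssim_h\|\omega\|_{\mathcal A}+\|v\|_s$.

*Proof.* By (3.3) it suffices to show that $\|\nabla_yv\|_{\mathcal A}\le\kappa\|\nabla v\|_{\mathcal A}+C(\kappa,s)\|v\|_s$ for every $\kappa>0$. In view of (3.2), only the $X$ norm remains. For $k\ge n$,
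$$\|\Lambda_k\Pi_k\nabla_yv\|\le C(s)\big(2^{-n}\|\Lambda_k\Pi_k\nabla v\|+2^{k\sigma}\|(1-S_{k-n})\nabla_yv\|\big).$$
The last term, and the terms with $k<n$, have $\ell^2$ norm at most $C(n,s)\|v\|_s$. Take $n$ large. ∎

**Lemma 6.** *Let $w=W/z$ and $\mathcal B=L^2_zH^\sigma\cap L^\infty_zH^\mu$. Then $\nabla W,\ w,\ D_tL\in\mathcal B$ and $\nabla U\in X$. For $j\ge10$,*

$$|(\partial_t+V_y\cdot\nabla)h_j-N\cdot V_j|_0\lesssim c_j\lambda^{-s}.\tag{3.5}$$

*Proof.* Apply (2.5) to $V_y\cdot\nabla h$ with $\alpha=1$, $\beta=\gamma$. This gives (3.5). Next,
$$\partial_z(N\cdot v_j)=\partial_zN\cdot v_j+J\operatorname{div}^\varphi v_j-J\nabla_y\cdot\Delta_jv_y$$
is $O(c_j\lambda^{1-s})$ in $L^2$, by (3.1), (3.2) and (3.4). By (2.1), $|N\cdot V_j|_0\lesssim c_j\lambda^{1/2-s}$. The same bound therefore holds for $(\partial_t+V_y\cdot\nabla)h_j$.

Write $\nabla\psi_j=\mathsf k(\cdot,z)*h_j$, where $\int(1+\lambda|y|)|\mathsf k|\,dy\lesssim\lambda$ and $\mathsf k=0$ for $|z|\ge C/\lambda$. With $\bar D=\partial_t+v_y\cdot\nabla_y$,
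$$\bar D\nabla\psi_j=\mathsf k*(\partial_t+V_y\cdot\nabla)h_j+\int \mathsf k(y-y',z)\big(v_y(y,z)-v_y(y',0)\big)\cdot\nabla h_j(y')\,dy' .$$
As $v$ is Lipschitz, $|\bar D\nabla\psi_j(z)|_0\lesssim c_j\lambda^{3/2-s}\mathbf 1_{|z|\le C/\lambda}$. By (2.4),
$$|[\Delta_j,v_y]\cdot\nabla_y\nabla\psi(z)|_0\lesssim c_j(z)\lambda^{-\sigma}|\nabla\psi(z)|_\sigma .$$
The low frequencies are controlled by $\partial_th\in H^\sigma$. Hence $\bar D\nabla\psi\in\mathcal B$.

Now
$$\nabla_y(JW)=\nabla_yv\cdot N-\bar D\nabla_y\psi,\qquad \partial_z(JW)=-J\nabla_y\cdot v_y-\bar D\partial_z\psi ,$$
so $\nabla(JW)\in\mathcal B$. Hardy's inequality gives $w\in\mathcal B$. The identities $J\nabla W=\nabla(JW)-w\,z\nabla J$ and $D_tL=\bar DL+w\,z\partial_zL$ give the other two inclusions in $\mathcal B$.

Finally, $v,N,J^{-1},\partial_t\psi$ are bounded and have gradients in $X$. For the last one, note that $\nabla\partial_t\psi\in H^n_{co}$ for all $n$. So $\nabla W\in X$ by Lemma 4(b). ∎

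**Lemma 7.** *If $\eta=\eta(s)$ is small enough, then*

$$\text{(a)}\ \ \|[\Delta_j,U]\cdot\nabla v\|\lesssim c_j\lambda^{-s},\qquad\qquad \text{(b)}\ \ \|[\Delta_j,U]\cdot\nabla f\|\lesssim c_j\lambda^{-\tau}\|f\|_{\mathcal A}.$$

*Proof.* The tangential parts are covered by (2.3) in (a) and by (2.4) in (b), with $\alpha=1$. It remains to treat $[\Delta_j,W]\partial_z$.

(a) Put $\ell_j(z)=\min(\lambda^{-1},|z|\lambda^{-\rho})$. Since $W$ is Lipschitz and $w\in L^\infty_zC^\rho$, the first term of (2.2) is $\lesssim\ell_j|\tilde\Delta_j\partial_zv|_0$. The second is controlled by $\|\nabla_yW\|_\sigma\|\partial_zv\|_\infty$. So it suffices to bound $\sum_j\lambda^{2s}\|\ell_j\partial_zv_j\|^2$.

Fix $z$ and split $v_j=\sum_k\Pi_kv_j$ according to whether $2^k\ell_j(z)<1$. The low part contributes at most $C\lambda^s\mathcal M(|v_j|_0)(z)$, where $\mathcal M$ is the maximal function in $z$. This is bounded in $\ell^2_jL^2_z$.

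In the high part, $2^k\ge\lambda$ and $2^k|z|\ge\lambda^\rho$. We have
$$\lambda^s\ell_j\le\min\{\lambda^\sigma,\ |z|^\eta\lambda^{\rho(K-\eta)}\},\qquad \Lambda_k\ge\min\{2^{k\sigma},\ |z|^\eta(2^k|z|)^{K-\eta}\}.$$
Therefore
$$\lambda^s\ell_j/\Lambda_k\le(\lambda2^{-k})^\sigma+\big(\lambda^\rho/(2^k|z|)\big)^{K-\eta}.$$
On the high part this matrix has bounded row and column sums, uniformly in $z$. Schur's test bounds the contribution by $\|\partial_zv\|_X$.

(b) Let $\|f\|_{\mathcal A}=1$ and write $\partial_zf=\sum_k\partial_z\Pi_kf$. On $I_k=\{z\le-2^{k(\rho-1)}\}$ we have $\Lambda_k=2^{k\sigma}$, so $\|\mathbf 1_{I_k}\partial_z\Pi_kf\|_{\tau-1}\lesssim2^{-k\delta}$. These pieces are handled by (2.4).

The remaining pieces are indexed by $k$ and by dyadic $d\le1$. Put
$$F=\mathbf 1_{\{d/2<|z|\le d\}\setminus I_k}\,z\partial_z\Pi_kf,\qquad \xi=2^kd .$$
We must sum the norms $\|[\Delta_j,w]F\|$. Since $K-\eta\ge\sigma/\rho$,
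$$\|F\|_\infty+\|F\|_\tau\lesssim\xi,\qquad \|F\|\lesssim\xi\,d^{-\eta}(1+\xi)^{-\sigma/\rho}.$$

For $\tau'\ge\tau$ close to $\tau$, let $\theta=(\sigma-\tau')/(\sigma-\mu)$. By interpolation, $w\in L_z^{2/(1-\theta)}H^{\tau'}$. Using (2.3), Hölder's inequality and $|F|_\infty\lesssim|F|_0^{1-1/\tau}|F|_\tau^{1/\tau}$, we obtain
$$\lambda^{\tau'}\|[\Delta_j,w]F\|\lesssim\|F\|_{\tau'-\rho}+\|F\|_\infty^{1-\theta}\|F\|^\theta_{L^2_zL^\infty_y}\lesssim\xi\,d^{-\eta}(1+\xi)^{-\alpha},$$
where
$$\alpha=\frac\sigma{\rho\tau}\min\{\rho+\tau-\tau',\ \theta(\tau-1)\}.$$
At $\tau'=\tau$ we have $\theta=2\delta/(1+\delta)$. As $\tau-1\ge\frac12+2\delta$, this gives $\theta(\tau-1)\ge\rho$, so $\alpha=\sigma/\tau>1$. Fix $\tau'>\tau$ with $\alpha>1$. This choice does not depend on $\eta$.

We also have the crude bound $\|[\Delta_j,w]F\|\lesssim d^{1/2}\|w\|_{L^\infty_zL^2_y}\|F\|_\infty\lesssim\xi d^{1/2}$. The geometric mean of the two bounds, with weights $1-4\eta$ and $4\eta$, gives
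$$\|[\Delta_j,w]F\|\lesssim\lambda^{-\tau'(1-4\eta)}\,d^\eta\,\xi\,(1+\xi)^{-\alpha(1-4\eta)} .$$
**Fix $\eta>0$ so that $\tau'(1-4\eta)>\tau$ and $\alpha(1-4\eta)>1$.** The sum over $k$ and $d$ then converges, which proves (b). ∎

### 3.2 Pressure and viscosity

**Lemma 8.** *Let $\operatorname{div}(E\nabla\phi)=\operatorname{div}F+f$, with $\phi|_\Gamma=b$ and $\nabla\phi\in L^2$. Put $n_r=\|F\|_r+\|f\|_{r-1}+\|f\|_{L^{6/5}}+|b|_{r+1/2}$. For $j\ge1$,*

$$\|\nabla\phi_j\|\lesssim_h\|F_j\|+\lambda^{-1}\|f_j\|+\lambda^{1/2}|b_j|_0+\|[\Delta_j,E]\nabla\phi\|.\tag{3.6}$$

*(a) If $0\le r\le\sigma$, then $\|\nabla\phi\|_r\lesssim_hn_r$. The same bound holds for $\nabla_y\phi$ and $(E\nabla\phi-F)_3$ in $L^\infty_zH^{r-1/2}$. If in addition $r>3/2$, then $\|\nabla\phi\|_\infty\lesssim_hn_r+\|F\|_\infty$.*

*(b) For every $r\ge0$, $\|\nabla\phi\|_r\lesssim_hn_r+|h|_{r+1/2}\|\nabla\phi\|_\infty$.*

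*Proof.* For (3.6), apply $\Delta_j$ and test with $\phi_j-e^{\lambda z}b_j$. The bound $\|\nabla\phi\|\lesssim_hn_0$ is the energy estimate together with $\dot H^1_0\subset L^6$. The bounds on $\|\nabla\phi\|_r$ follow from (3.6) by induction in steps of $1/2$, using (2.4) for (a) and (2.3) for (b), with $\alpha=1/2$.

The equation gives $\partial_z(E\nabla\phi-F)_3=f-\nabla_y\cdot(E\nabla\phi-F)_y$, so (2.1) yields the $L^\infty_z$ bounds. The last claim in (a) follows because $E_{33}$ is bounded below. ∎

Let $Y=\nabla^\varphi q^E$. Since $\operatorname{tr}(\nabla^\varphi v)^2\in L^1\cap L^2_zH^\tau$, Lemma 8 and (3.3) give

$$\|Y\|_\infty+\|\nabla q^E\|_{s-\frac12}+\|Y\|_{s-\frac12}+\|\nabla Y\|_\nu+\|Y\|_{C^{1/2}(\mathcal S)}\lesssim1.\tag{3.7}$$

The Hölder bound holds in $y$ because $Y\in L^\infty_zH^\sigma$, and in $z$ because $\partial_zY\in L^2_zL^\infty_y$.

For the rest of this section let $\varepsilon>0$, and write $q=q^E+\varepsilon\pi$. Then $\Delta^\varphi\pi=0$ and $\pi|_\Gamma=L\nabla V$. The maximum principle, Lemma 8 and (2.1) give

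$$\|\pi\|_\infty+\|\nabla\pi\|_{\tau-1}\lesssim1,\qquad \|\nabla\pi\|_\nu\lesssim_h\|\nabla v\|_{s-\frac12}.\tag{3.8}$$

Put $\mathcal D=1+\sqrt\varepsilon\|\nabla^2v\|_\nu$. Since $H^\nu$ is an algebra, (2.1), (3.1) and (3.8) give

$$\|\nabla v\|_{L^\infty_zH^\nu}\lesssim\varepsilon^{-1/4}\mathcal D^{1/2},\qquad \|\nabla(L\nabla v)\|_\nu+\|\nabla\pi\|_\nu\lesssim\varepsilon^{-1/2}\mathcal D.\tag{3.9}$$

With $\mathbb F=2S^\varphi v-\pi I$, the momentum equation reads $D_tv+Y=\varepsilon\operatorname{div}^\varphi\mathbb F$, and $\mathbb FN=0$ on $\Gamma$.

**Lemma 9.** *Let $j\ge10$.*

*(a) For $\phi\in H^1_0(\mathcal S)$,*
$$|\langle[\Delta_j,\operatorname{div}^\varphi]F,\phi\rangle|\lesssim_hc_j\lambda^{-\sigma}\|F\|_\nu\big(\|\nabla\phi\|+\lambda\|\phi\|\big).$$
*The same bound holds for $[\Delta_j,\Delta^\varphi]f$, with $F=\nabla f$ on the right.*

*(b) Let $r\ge s-\frac12$ and $Z_r=1+|h|_{r+1/2}+\|\nabla v\|_{r-\gamma}$. Then*

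$$\tfrac12\tfrac d{dt}\|v_j\|_J^2+c\varepsilon\|\nabla v_j\|^2\le-\langle Y_j+[\Delta_j,U]\cdot\nabla v,\,v_j\rangle+C_r\,\varepsilon c_j^2\lambda^{-2r}Z_r^2,\tag{3.10}$$

*where $c>0$ depends only on $R$ and $\|\nabla\psi\|_\infty$. Note that $Z_{s-1/2}\lesssim1$.*

*Proof.* For $\phi\in H^1$, integration by parts and the Piola identity give

$$\begin{aligned}\langle\Delta_j\operatorname{div}^\varphi F,\phi\rangle={}&-\langle F_j,\nabla^\varphi\phi\rangle-\int[\Delta_j,B]F\cdot\nabla(J\phi)\\&-\langle[\Delta_j,\operatorname{div}B]\cdot F,\phi\rangle+\int_\Gamma J\phi\,\Delta_j(J^{-1}N\cdot F).\end{aligned}\tag{3.11}$$

Since $\nabla J\in L^2_zL^\infty_y$, (2.1) gives $\|\nabla(J\phi)\|\lesssim_h\|\phi\|_{H^1}$.

(a) By (2.4), $\|[\Delta_j,B]F\|\lesssim_hc_j\lambda^{-\sigma}\|F\|_\nu$. Since $H^\nu$ is an algebra, $[\Delta_j,\operatorname{div}B]\cdot F$ has norm $\lesssim_hc_j\lambda^{-\nu}\|F\|_\nu$ in $L^1_zL^2_y$. Pair this with $\|\phi\|_{L^\infty_zL^2_y}\le\lambda^{-1/2}(\|\nabla\phi\|+\lambda\|\phi\|)$. For the Laplacian, use
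$$[\Delta_j,\Delta^\varphi]f=[\Delta_j,\operatorname{div}^\varphi]\nabla^\varphi f+\operatorname{div}^\varphi[\Delta_j,B^T]\nabla f.$$

(b) Take $F=\mathbb F$ and $\phi=v_j$ in (3.11). The boundary term vanishes. With $\pi|_\Gamma=L\nabla V$, set
$$\begin{aligned}e_j={}&\|v_j\|+\|[\Delta_j,B]\nabla v\|+\|[\Delta_j,B]\mathbb F\|+\lambda^{-1}\|[\Delta_j,\nabla B]\mathbb F\|\\&+\lambda^{-1/2}|[\Delta_j,L]\nabla V|_0+\lambda^{-1}\|[\Delta_j,E]\nabla\pi\| .\end{aligned}$$
We have $\|\operatorname{div}^\varphi v_j\|\lesssim e_j$, and (3.6) gives $\|\pi_j\|\lesssim\|\nabla v_j\|+e_j$. By Korn's inequality,
$$\langle\Delta_j\operatorname{div}^\varphi\mathbb F,v_j\rangle\le-2\|S^\varphi v_j\|_J^2+Ce_j(\|\nabla v_j\|+e_j)\le-c\|\nabla v_j\|^2+Ce_j^2 .$$

It remains to show $e_j\lesssim c_j\lambda^{-r}Z_r$. By (3.8), $\nabla\pi\in L^2_zH^{1/2}$. Insert $|S_k\nabla\pi|_\infty\lesssim2^{k/2}|\nabla\pi|_{1/2}$ in (2.2). For $0<r'\le r-1$ this gives
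$$\|[\Delta_j,E]\nabla\pi\|\lesssim c_j\lambda^{-r'}\big(\|\nabla\pi\|_{r'-\gamma}+|h|_{r+1/2}\big).$$
Moser's inequality gives $|L\nabla V|_{r-\gamma-1/2}\lesssim Z_r$. Induction on $r'$ in (3.6) then yields $\|\nabla\pi\|_{r-1-\gamma}\lesssim Z_r$. This controls the last term of $e_j$, and it shows that $\|\nabla_y\mathbb F\|_{r-1-\gamma}\lesssim Z_r$.

As $\nabla v,\mathbb F\in L^\infty$, the other commutators are controlled by (2.3), except the one with $\nabla B$. For that one, use (2.2) and $|\nabla_yS_j\nabla B|_\infty\lesssim\lambda^{2-\gamma}$, which follows from (3.1). ∎

## 4. The uniform a priori estimate

**Proposition 10.** *There are $M$ and $T_0\in(0,1]$, depending only on $s,g,R$, with the following property. Let $0<\varepsilon\le1$ and $T\le T_0$. Let $(v,h)$ be a solution on $[0,T]$, of class $H^\infty$ in space and time, whose data satisfy (1.5). Then*
$$\sup_{[0,T]}\mathcal N\le M,\qquad\int_0^T\mathcal D^2\,dt\le M,\qquad J,a\ge\frac1{2R}.$$

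By continuity, it suffices to assume these bounds and improve them. Below, $C_0$ depends only on $s,g,R$. The symbol $o(1)$ denotes a quantity bounded by $C(M)T^\theta$ for some $\theta>0$; an example is $\int_0^T\mathcal D^{3/2}dt$. We choose $T_0$ after $M$, so every $o(1)$ may be absorbed into $C_0$.

### Step 1. The Jacobian and the Taylor coefficient

By Lemma 6, $\|D_t\nabla\psi\|_\infty\lesssim1$. Hence $J\ge1/R-o(1)$ and $\|\nabla\psi\|_\infty\le C_0$.

Commute $D_t$ with the pressure equation, using $[D_t,\nabla^\varphi]=-(\nabla^\varphi v)^T\nabla^\varphi$. This gives
$$\Delta^\varphi D_tq^E=\operatorname{div}^\varphi(F_1+F_2)+2\operatorname{tr}(\nabla^\varphi v)^3,\qquad D_tq^E|_\Gamma=gV_3,$$
where
$$F_1=(\nabla^\varphi v)^TY+3Y\cdot\nabla^\varphi v,\qquad F_2=-2\varepsilon(\Delta^\varphi v-\nabla^\varphi\pi)\cdot\nabla^\varphi v .$$
We have $F_1\in L^\infty\cap L^2_zH^\tau$, and (3.9) gives $\|F_2\|_\nu\lesssim\varepsilon^{1/4}\mathcal D^{3/2}$. Apply Lemma 8(a) with $r=\nu$ to the part generated by $F_2$, and with $r=\tau$ to the rest. Since $D_tY=\nabla^\varphi D_tq^E-(\nabla^\varphi v)^TY$, we obtain
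$$D_tY=O_{L^\infty}(1)+O_{L^2_zL^\infty_y}(\varepsilon^{1/4}\mathcal D^{3/2}).$$

Let $\ell=\kappa\sqrt\varepsilon$ and define
$$a^\sharp=g-\frac1\ell\int_{-\ell}^0Y_3\,dz .$$
We use (3.7), the bound $|U-(V_y,0)|\lesssim|z|$, and Cauchy–Schwarz in $z$. For $\kappa=\kappa(M)$ small they give

$$|a-a^\sharp|_\infty\le\frac{\varepsilon^{1/4}}{8R},\qquad|(\partial_t+V_y\cdot\nabla)a^\sharp|_\infty\lesssim\mathcal D^{3/2}.\tag{4.1}$$

Integrating along the flow of $V_y$, we get $\frac3{4R}-o(1)\le a,a^\sharp\le C_0$.

### Step 2. Tangential derivatives

We claim that

$$\sup_{[0,T]}\big(\|v\|_s^2+|h|_s^2\big)+\varepsilon\int_0^T\|\nabla v\|^2_{s-\frac12}\,dt\le C_0.\tag{4.2}$$

The physical energy $\|v\|_J^2+g|h|_0^2$ decreases, which handles the blocks $j<10$. Let $j\ge10$.

Apply $\Delta_j$ to the identity $\nabla q^E=(Y_y,0)+Y_3\nabla\varphi$. By (2.5) with $\alpha=\beta=\frac12$ and (3.7),
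$$Y_j=\nabla^\varphi q^E_j-Y_3\nabla^\varphi\psi_j+O_{L^2}(c_j\lambda^{-s})=\nabla^\varphi Q+O_{L^2}(c_j\lambda^{-s}),\qquad Q=q^E_j-Y_3\psi_j .$$
In the second equality we used $\|\psi_j\nabla Y\|\lesssim|h_j|_0\|\nabla Y\|_{L^2_zL^\infty_y}$.

Now $Q|_\Gamma=ah_j$ and $\|Q\|\lesssim c_j\lambda^{-s-1/2}$. Integrate by parts in (3.10), with $r=s-\frac12$, and use (3.4) and Lemma 7(a):

$$\tfrac12\tfrac d{dt}\|v_j\|_J^2+c\varepsilon\|\nabla v_j\|^2\le-\int_\Gamma ah_j\,N\cdot V_j+C(1+\varepsilon\lambda)c_j^2\lambda^{-2s}.\tag{4.3}$$

By Step 1, $c\ge1/C_0$.

*Case $\varepsilon\lambda\le1$.* By (3.5) and (4.1),
$$\tfrac12\tfrac d{dt}\int a^\sharp h_j^2=\int a^\sharp h_j\,N\cdot V_j+O(\mathcal D^{3/2}c_j^2\lambda^{-2s}).$$
Add this to (4.3). The leftover boundary term contains $a-a^\sharp$, so it is at most
$$C\varepsilon^{1/4}|h_j|_0\|v_j\|^{1/2}\|\nabla v_j\|^{1/2}\le\tfrac c2\varepsilon\|\nabla v_j\|^2+Cc_j^2\lambda^{-2s}.$$
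Multiply by $\lambda^{2s}$, integrate in time and sum. These blocks contribute $C_0+o(1)$ to (4.2).

*Case $\varepsilon\lambda>1$.* As $|V_j|_0\lesssim\lambda^{-1/2}\|\nabla v_j\|$, the dissipation absorbs the boundary term in (4.3):
$$\tfrac d{dt}\|v_j\|_J^2+c\varepsilon\|\nabla v_j\|^2\lesssim\varepsilon\lambda\,c_j^2\lambda^{-2s}.$$
First use $\|\nabla v_j\|\ge\lambda\|v_j\|/2$ as a damping term. Then integrate the same inequality and divide by $\varepsilon\lambda$. The two results are
$$\lambda^{2s}\|v_j(t)\|^2\le C_0\lambda^{2s}\|v_j(0)\|^2+C\min(\lambda T,\lambda^{-1}),$$
$$\lambda^{2s-1}\int_0^T\|\nabla v_j\|^2dt\le C_0\lambda^{2s}\|v_j(0)\|^2+C\int_0^Tc_j^2\,dt .$$
Both sum to $C_0+o(1)$. Finally, (3.5) gives
$$\lambda^s|h_j(t)|_0\le\lambda^s|h_j(0)|_0+C\int_0^T\big(c_j+\lambda^{s-1/2}\|\nabla v_j\|\big)dt,$$
and the integral is $o(1)$ in $\ell^2$. This proves (4.2).

From now on, the constants in $\lesssim_h$ are of type $C_0$.

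### Step 3. The dissipation

Let $\mathcal L=D_t-\varepsilon\Delta^\varphi$ and $G=\nabla^\varphi v$. Then $\mathcal LG=-\nabla^\varphi Y-\varepsilon(\nabla^\varphi)^2\pi-G^2$. Since $\Theta=LG$,
$$\mathcal L\Theta=F_0+F_1+\operatorname{div}^\varphi F_2,\qquad\Theta|_\Gamma=0,$$
where, up to signs and contractions,
$$F_0=L\nabla Y+LG^2+(D_tL)G,\quad F_1=\varepsilon\nabla^\varphi L\,(\nabla^\varphi\pi+\nabla^\varphi G),\quad F_2=\varepsilon(L\nabla^\varphi\pi+G\nabla^\varphi L).$$
By Lemma 6 and (3.7)–(3.9),
$$\|F_0\|_\nu\lesssim1,\qquad \|F_1\|_{L^1_zH^\nu}\|\Theta\|_{L^\infty_zH^\nu}\lesssim\mathcal D^{3/2},\qquad \varepsilon^{-1}\|F_2\|_\nu^2\le C_0\varepsilon\|\nabla v\|^2_{s-\frac12}+C\mathcal D .$$
So the $L^2$ energy estimate and (4.2) give $\sup_t\|\Theta\|^2+\varepsilon\int\|\nabla\Theta\|^2\le C_0$.

Next apply $\Delta_j$, test with $\lambda^{2\nu}\Theta_j$, and sum over $j\ge10$. Lemmas 7(b) and 9(a) control the commutators, and we find
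$$\varepsilon\int_0^T\|\nabla\Theta\|_\nu^2\,dt\le C_0+C_0\,\varepsilon\int_0^T\|\nabla\Theta\|_\nu\|\nabla\Theta\|_{\nu-\frac12}\,dt .$$
Interpolation with the $L^2$ estimate absorbs the last term. By (3.3) and (3.9),
$$\sqrt\varepsilon\big(\|\nabla^2v\|_\nu+\|\nabla\omega\|_\nu\big)\le C_0\sqrt\varepsilon\big(\|\nabla\Theta\|_\nu+\|\nabla v\|_{s-\frac12}\big)+C\mathcal D^{1/2}.$$
We conclude that

$$\sup_{[0,T]}\|\omega\|^2+\int_0^T\big(\mathcal D^2+\varepsilon\|\nabla\omega\|_\nu^2\big)dt\le C_0.\tag{4.4}$$

### Step 4. The vorticity in $L^\infty$ and in $L^2_zH^\tau$

We have $\mathcal L\omega=\omega\cdot\nabla^\varphi v$ and $\omega|_\Gamma=L\nabla V$. By (3.2) and (4.2),

$$\sup_t\big|\omega|_\Gamma\big|_\mu\le C_0M^{1/2}.\tag{4.5}$$

The maximum principle therefore gives $\|\omega\|_\infty\le C_0M^{1/2}$.

For $j\ge10$, split $\omega_j=f+\phi$, where
$$(\mathcal L+\varepsilon\lambda^2)f=0,\qquad f|_\Gamma=\omega_j|_\Gamma,\qquad f(0)=0 .$$
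Equivalently, $\phi\in L^2_tH^1_0$ is the variational solution of $(\mathcal L+\varepsilon\lambda^2)\phi=(\mathcal L+\varepsilon\lambda^2)\omega_j$ with $\phi(0)=\omega_j(0)$. We claim that

$$\sup_t\|f\|^2\le C_0\lambda^{-1}\sup_t\big|\omega_j|_\Gamma\big|_0^2\le C_0M\lambda^{-2\tau-\delta}.\tag{4.6}$$

The second inequality is (4.5). To prove the first, let $d(z)=\int_0^{|z|}e^{-C_1\sqrt x}dx$. By (3.1), $|\Delta^\varphi z|\le C_0|z|^{-1/2}$. Hence $\Delta^\varphi d\le0$ for a large constant $C_1$ of type $C_0$.

Fix $t_1\le T$. For $t<t_1$ put
$$\Xi=\vartheta(d/\ell),\qquad \ell=\kappa\sqrt{\varepsilon(t_1-t)},\qquad \vartheta(x)=1-(1-x)_+^2 .$$
Take $\kappa$ so small that $|d'|\ge\frac12$ where $d\le\kappa$. On $\{d<\ell\}$ we then have
$$\partial_t\Xi\le\frac1{4(t_1-t)},\qquad \varepsilon\Delta^\varphi\Xi\le-\frac1{C_0\kappa^2(t_1-t)},$$
and $\Xi=1$ elsewhere. By concavity, $|W\partial_z\Xi|\lesssim|z\partial_z\Xi|\le\Xi$. So $(D_t+\varepsilon\Delta^\varphi)\Xi\le C\Xi$ for a small $\kappa$ independent of $M$.

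Test the equation for $f$ with $\Xi f$, which vanishes on $\Gamma$, and integrate by parts twice:
$$\frac d{dt}\langle\Xi f,f\rangle+(2\varepsilon\lambda^2-C)\langle\Xi f,f\rangle\le\varepsilon\int_\Gamma E_{33}|\partial_z\Xi||f|^2\le C_0\sqrt{\frac\varepsilon{t_1-t}}\;\big|\omega_j|_\Gamma\big|_0^2 .$$
As $t\to t_1$ we have $\Xi\to1$. Since $\int_0^\infty\sqrt{\varepsilon/t}\,e^{-2\varepsilon\lambda^2t}dt\le2/\lambda$, this proves (4.6).

The other part satisfies
$$\mathcal L\phi=\Delta_j(\omega\cdot\nabla^\varphi v)-[\Delta_j,U]\cdot\nabla\omega+\varepsilon[\Delta_j,\Delta^\varphi]\omega+\varepsilon\lambda^2f .$$
Because $\omega_j=\tilde\Delta_j(f+\phi)$, we have $\lambda\|\phi\|\le C_0(\|\nabla\phi\|+\lambda\|f\|)$. Test with $\phi$ and use Lemmas 7(b) and 9(a):
$$\tfrac d{dt}\|\phi\|_J^2+C_0^{-1}\varepsilon\lambda^2\|\phi\|_J^2\le\|\phi\|_J^2+C_0\varepsilon\lambda^2\|f\|^2+c_j^2\lambda^{-2\tau}\big(C+C_0\varepsilon\|\nabla\omega\|_\nu^2\big).$$
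Thanks to the damping, the term with $f$ contributes at most $C_0\sup_t\|f\|^2$ to $\|\phi\|^2$. Summing over $j$ with (4.4) and (4.6), we obtain

$$\sup_{[0,T]}\big(\|\omega\|_\infty+\|\omega\|_\tau\big)\le C_0M^{1/2}.\tag{4.7}$$

### Step 5. The vorticity in $X$

Let $k\ge10$. Let $\beta(z)=\beta_0(2^kz)$, where $\beta_0$ is smooth, vanishes for $z\ge-1$ and equals $1$ for $z\le-2$. Put $f=\beta\omega$, and extend $U,J,E$ evenly. On $\mathbb R^3$,
$$\begin{aligned}\partial_t(Jf)+\operatorname{div}(UJf)-\varepsilon\operatorname{div}(E\nabla f)={}&\beta J\omega\cdot\nabla^\varphi v+JW\beta'\omega\\&-2\varepsilon\operatorname{div}(\omega E\nabla\beta)+\varepsilon\omega\operatorname{div}(E\nabla\beta).\end{aligned}$$
The cutoff errors are supported where $\Lambda_k\lesssim2^{-k\eta}$.

Let $G=\Pi_k(Jf)$. Apply Lemma 4(c) to $U$ with $\alpha=1$, and to $E$ and $J^{-1}$ with $\alpha=\frac12$. This gives
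$$\partial_tG+U\cdot\nabla G-\varepsilon\operatorname{div}(J^{-1}E\nabla G)=H_0+\varepsilon\operatorname{div}H_1,$$
$$\|\Lambda_kH_0\|\lesssim c_k+\varepsilon4^k2^{-k\eta},\qquad\|\Lambda_kH_1\|\lesssim2^{k/2}.$$

Test with $\Lambda_k^2G$. We use the following facts:

- $\|\Lambda_kG\|\lesssim c_k$ and $2^k\|\Lambda_kG\|\lesssim\|\Lambda_k\nabla G\|$.
- $|W\Lambda_k'|\lesssim\Lambda_k$, because $|W|\lesssim|z|$.
- $|\Lambda_k'|\le2^k(\kappa\Lambda_k+C_\kappa2^{-k\eta})$ for every $\kappa>0$, because $|\Lambda_k'|\le K2^k(1+2^kz_-)^{-1}\Lambda_k$.

For small $\kappa$ they give
$$\tfrac d{dt}\|\Lambda_kG\|^2+C^{-1}\varepsilon4^k\|\Lambda_kG\|^2\lesssim c_k^2+\varepsilon4^k2^{-k\eta}.$$
Hence
$$\|\Lambda_kG(t)\|^2\le\|\Lambda_kG(0)\|^2+C\int_0^Tc_k^2\,dt+C2^{-k\eta}\min(1,4^kT).$$
The last two terms sum to $o(1)$. Also $\|\Lambda_k(G-\Pi_k(J\omega))\|\le C_02^{-k\eta}\|\omega\|$. With (4.4) we obtain $\|J\omega\|_X\le C_0$.

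### Conclusion

By (4.7) and Step 5, $\|\omega\|_{\mathcal A}\le C_0\|J\omega\|_{\mathcal A}\le C_0M^{1/2}$. Lemma 5, (4.2) and (4.4) now give $\sup_t\mathcal N\le C_0M^{1/2}$ and $\int\mathcal D^2\le C_0$. Choose $M$ large, and then $T_0$ small. Together with Step 1, this strictly improves all the assumed bounds. ∎

## 5. Existence and uniqueness for $\varepsilon>0$

### 5.1 Smooth compatible data

**Lemma 11.** *Fix $\varepsilon>0$. Let a solution on $[0,T)$ have $H^\infty$ data, $\sup_t\mathcal N<\infty$ and $\inf J>0$. Then it is $H^\infty$ in space and time on $(t_0,T)$, for every $t_0>0$.*

*Proof.* Constants here may depend on $\varepsilon$. For $r\ge s-\frac12$, Lemma 8(b), (2.3) and Moser's inequality give
$$\|Y_j\|+\|[\Delta_j,U]\cdot\nabla v\|\lesssim c_j\lambda^{1-r}Z_r,\qquad \tfrac d{dt}|h|_{r+\frac12}\lesssim|h|_{r+\frac12}+|V|_{r+\frac12}.$$
Combining these with (3.10), we get
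$$\frac d{dt}\Big(\sum_{j\ge10}\lambda^{2r}\|v_j\|_J^2+|h|^2_{r+\frac12}\Big)+C^{-1}\|\nabla v\|_r^2\lesssim Z_r^2 .$$
The term $\|\nabla v\|_{r-\gamma}$ in $Z_r$ is absorbed by interpolation, and Gronwall's lemma applies. To ensure finiteness, first replace $2^{jr}$ by $\min(2^{jr},n2^{j(s-1/2)})$ and then let $n\to\infty$. The dyadic estimates are uniform in $n$, since they use only that consecutive weights have ratio between $2^{s-1/2}$ and $2^r$. Thus all tangential derivatives of $v$ and $h$ lie in $L^\infty_tL^2$, and those of $\nabla v$ lie in $L^2_tL^2$.

Let $\mathcal H_k$ be the space of $f$ with $\partial_t^i\partial_y^\alpha f\in L^2((t_0,T)\times\mathcal S)$ for $i\le k$, all $\alpha$ and all $t_0>0$. Suppose $v,\nabla v\in\mathcal H_k$, as we have just shown for $k=0$. Then $h\in H^{k+1}_tH^\infty$, and $v$ and the coefficients are multipliers of $\mathcal H_k$. So $v\cdot\nabla^\varphi v\in\mathcal H_k$, and differentiating the elliptic problems gives $\nabla q\in\mathcal H_k$.

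Differentiating the momentum equation, we obtain a Dirichlet problem
$$\partial_t\Theta-\varepsilon\Delta^\varphi\Theta=F_0+\partial_zF_1,\qquad F_0,F_1\in\mathcal H_k .$$
Linear energy estimates, with a cutoff in time, give $\nabla\Theta\in\mathcal H_k$. By (3.3), $\nabla^2v\in\mathcal H_k$. It follows that $v\in\mathcal H_{k+1}$ and $\partial_zF_1\in\mathcal H_k$. Maximal $L^2$ regularity now gives $\Theta\in\mathcal H_{k+1}$, so $\nabla v\in\mathcal H_{k+1}$.

By induction, $v$ and $\nabla v$ lie in every $\mathcal H_k$. Higher $z$-derivatives follow by solving the equations for $\partial_z^2v$ and $\partial_z^2q$. ∎

Take compatible $H^\infty$ data satisfying (1.5). Theorem A with $m$ large gives a local solution in our sense. Its normalization $J\ge1$ is met by temporarily enlarging $A$; this change of variables preserves $\Gamma$ and is harmless since $m$ is arbitrary.

By interpolation, $\mathcal N$, $J$ and $a$ are continuous at $t=0$. By Lemma 11 the solution is smooth for $t>0$. So Proposition 10, with $2R$ in place of $R$, applies from any small initial time.

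Suppose the maximal existence time $T^*$ satisfied $T^*\le T_0$. By Proposition 10 and Lemma 11, the solution would have an $H^\infty$ limit at $T^*$ satisfying the compatibility and Taylor conditions. Theorem A would extend it, a contradiction. The solution therefore exists on $[0,T_0]$ and satisfies (1.6).

### 5.2 General data

**Lemma 12.** *Data satisfying (1.5) are the limit in $H^1(\mathcal S)\times H^s$ of compatible $H^\infty$ data satisfying (1.5) with $R$ replaced by $C(s,g,R)$.*

*Proof.* Let $\theta\in C_c^\infty(1,2)$ have integral $1$, and define
$$\mathcal R_nf=S_n\int\theta(t)f(y,z-2^{-n}t)\,dt .$$
Since $\Lambda_k$ increases with depth, $\mathcal R_n$ is uniformly bounded on $\mathcal A$. Put $h^n=S_nh_0$ and $\tilde v=\mathcal R_nv_0$. A superscript $n$ marks the coefficients built from $h^n$; thus $P^n=S_nP$.

*The divergence.* The error
$$e=P^n:\nabla\tilde v=(P^n-P):\mathcal R_n\nabla v_0+[P,\mathcal R_n]:\nabla v_0$$
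satisfies $\|e\|_{L^1\cap L^2}\lesssim2^{-n}$, because $\nabla P\in L^2$ and $\nabla v_0\in L^2\cap L^\infty$. Its tangential frequencies are $\lesssim2^n$. For $\lambda\lesssim2^n$ write
$$\Delta_je=[\Delta_j,P^n]:\nabla\tilde v+(P^n\mathcal R_n-\mathcal R_nP):\nabla\Delta_jv_0+\mathcal R_n(P:\nabla\Delta_jv_0).$$
The operator $P^n\mathcal R_n-\mathcal R_nP$ has norm $\lesssim2^{-n\gamma}$ on $L^2$. With (2.3) and (3.4), each term is therefore $O(c_j\lambda^{1/2-s})$. Hence $\|e\|_{s-1/2}\lesssim1$, and interpolation gives $\|e\|_1\lesssim2^{-n/2}$.

Solve $\operatorname{div}(E^n\nabla\Psi)=e$ with $\Psi|_\Gamma=0$. Lemma 8(a) gives $\|\nabla\Psi\|_\infty\lesssim2^{-n/2}$. Since $|h^n|_{s+1/2}\lesssim2^{n/2}$, Lemma 8(b) and Moser's inequality give $\|\nabla^{\varphi^n}\Psi\|_s\lesssim1$.

The field $v^n=\tilde v-\nabla^{\varphi^n}\Psi\in H^\infty$ is divergence free and has the same curl as $\tilde v$. So Lemma 5 gives $\mathcal N(v^n,h^n)\lesssim1$. By Lemma 8 and (3.3), $v^n\to v_0$ in $H^1$.

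*The compatibility condition.* Add to $v^n$ the field
$$\operatorname{curl}^{\varphi^n}\big(\kappa^2\vartheta(z/\kappa)b(y)\big),\qquad b=\big(J^2|N|^{-2}\Theta\big)\big|_\Gamma .$$
Here $\vartheta\in C_c^\infty$ equals $z^2/2$ near $0$, and $b$ is computed from $(v^n,h^n)$. This field vanishes on $\Gamma$, and its curl there is $-J^{-2}|N|^2b$. By (3.3) it cancels $\Theta|_\Gamma$. As $\kappa\to0$, the field and its gradient tend to $0$ in every $H^m_{co}$, while the gradient is eventually bounded by $C|b|_\infty+1\lesssim1$. Choose $\kappa=\kappa_n$ small.

The resulting pressure gradients $Y^n$ converge in $L^2$ and are bounded in $C^{1/2}$, so $a^n\to a$ uniformly. Also $J^n\to J$ uniformly. ∎

By Section 5.1, the approximate solutions satisfy (1.6) on a common interval. By the equation and (3.7)–(3.9), $\partial_tv$ and $\nabla q$ are bounded in $L^2_tL^2$. Along a subsequence, $v,h,\nabla\psi$ converge locally uniformly and $\nabla^2v,\nabla q$ converge weakly. The limit is a solution with the given data, and it satisfies (1.6) and $J,a\ge1/C$.

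### 5.3 Uniqueness

Let $(v,h)$ and $(v',h')$ be solutions with the same data. Constants may depend on $\varepsilon$ and on the norms of both solutions. Write $f^*=f'-f$, and put
$$n=\|v^*\|+|h^*|_{1/2},\qquad n_1=n+\|\nabla v^*\|.$$
Then $\|L^*\|\lesssim n$. The energy estimate for the difference of the Euler pressures gives $\|Y^*\|\lesssim n_1$.

The surfaces satisfy $(\partial_t+V_y\cdot\nabla)h^*=V^*\cdot N'$. Hence $\frac d{dt}|h^*|^2_{1/2}\lesssim nn_1$ and $|\partial_th^*|_{-1/2}\lesssim n_1$. The latter gives $\|U^*\|_{L^2+L^\infty}\lesssim n_1$.

Test the equation
$$J'D_t'v^*+\varepsilon J^*\operatorname{div}^\varphi\mathbb F+J'(U^*\cdot\nabla v+Y^*)=\varepsilon\operatorname{div}(P\mathbb F)^*$$
with $v^*$. By (3.9) and (2.1), the second term contributes $O(\mathcal Dnn_1)$. The third contributes $O(nn_1)$. By Korn's inequality, the part of the right side that contains $S^\varphi v$ contributes at most $-C^{-1}\|\nabla v^*\|^2+Cn^2$. Since both fields are divergence free, the part that contains $\pi$ contributes $\varepsilon$ times
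$$\int\pi\,P^*:\nabla v^*-\int\pi^*P^*:\nabla v .$$
The first integral is $O(nn_1)$.

For the second, solve $\operatorname{div}(E'\nabla\Psi)=P^*:\nabla v$ with $\Psi|_\Gamma=0$. Lemma 8(a) with $r=1$ gives $\|\nabla\Psi\|_{L^\infty_zH^{1/2}}\lesssim n$. By Green's formula,
$$\int\pi^*P^*:\nabla v=\int_\Gamma\pi^*(E'\nabla\Psi)_3+\int E^*\nabla\pi\cdot\nabla\Psi=O(nn_1).$$
Here we used $|(L\nabla V)^*|_{-1/2}\lesssim n_1$, (3.8), and $H^{1/2}(\mathbb R^2)\subset L^4$. Since $\mathcal D\in L^2_t$, Young's inequality and Gronwall's lemma give $n=0$.

## 6. The Euler equations and the inviscid limit

Fix data satisfying (1.5) and let $\varepsilon\to0$. The compactness argument of Section 5.2 produces an Euler solution $(u,h)$ that satisfies (1.6) and $J,a\ge1/C$. By (3.7) and (4.1), the functions $a^\sharp$ converge weak-$*$ to its Taylor coefficient $a$, and

$$\|\partial_ta+\operatorname{div}(aV_y)\|_{L^{4/3}_tL^\infty}\le C.\tag{6.1}$$

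Let $(u',h')$ be any solution with viscosity $\varepsilon\in[0,1]$, and let $\Omega'$ be its domain. We prove (1.7) for this pair, with a constant depending only on the bounds for $\mathcal N$ and $1/J$. Taking $\varepsilon=0$ then gives uniqueness for Euler, which completes the proof of Theorem 1.

**The relative energy.** Extend the Euler solution above its surface by $\bar u=V(t,y)$ and $\bar p=gx_3$. On the surface, $\nabla(p-gx_3)=-aN$. Therefore
$$\partial_t\bar u+\bar u\cdot\nabla\bar u+\nabla\bar p=aN\mathbf 1_{x_3>h}.$$
Put
$$\tilde u=u'-\bar u,\qquad\zeta=h'-h,\qquad d=V'-V,\qquad \mathcal E=\int_{\Omega'}|\tilde u|^2+\int_{\mathbb R^2}a\zeta^2 .$$
We have $\nabla\bar u\in L^2\cap L^\infty(\Omega\cup\Omega')$ and $\|\psi'-\psi\|_{L^2+L^\infty}\lesssim|\zeta|_0$. So $\|\bar u\circ\Phi'-\bar u\circ\Phi\|\lesssim|\zeta|_0$, and $\mathcal E$ is comparable to $\|v'-v\|^2+|\zeta|_0^2$.

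By the Lipschitz bounds, $\tilde u=d+O(|\zeta|)$ on the vertical segment $h'-|\zeta|\le x_3\le h'$. Integrating over these segments and using Cauchy–Schwarz gives

$$\int|\zeta||d|^2\lesssim\mathcal E,\qquad\int|\zeta|^{3/2}|d|\lesssim\mathcal E.\tag{6.2}$$

Subtract the equations, multiply by $\tilde u$, and use the stress condition on $\partial\Omega'$:

$$\begin{aligned}\frac12\frac d{dt}\int_{\Omega'}|\tilde u|^2={}&-\int_{\Omega'}\tilde u\cdot(\tilde u\cdot\nabla\bar u)-2\varepsilon\int_{\Omega'}Su':S\tilde u+\int_{\Omega'}(p'-\bar p)\operatorname{div}\tilde u\\&+\int_{\mathbb R^2}\big(\bar p(y,h')-gh'\big)\,\tilde u(y,h')\cdot N'-\int_{\Omega'\setminus\Omega}a\,\tilde u\cdot N .\end{aligned}$$

**The interior terms.** The first term is $O(\mathcal E)$. The second is at most $\frac\varepsilon2\int_{\Omega'}|S\bar u|^2\lesssim\varepsilon$. In the third, $\operatorname{div}\tilde u=-\mathbf 1_{x_3>h}\operatorname{div}V_y$. On $\Omega'\setminus\Omega$ we have $|p'-\bar p|\lesssim|\zeta|+\varepsilon$, by (3.7) and (3.8). So the third term is $O(\mathcal E+\varepsilon^2)$.

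**The surface terms.** The function $\bar p(y,h')-gh'$ vanishes where $\zeta\ge0$. Where $\zeta<0$ it equals $-a\zeta+O(|\zeta|^{3/2})$, by (3.7). We also have
$$(\partial_t+V_y\cdot\nabla)\zeta=d\cdot N',\qquad N-N'=(\nabla\zeta,0).$$
By (6.2), the last two terms therefore add up to
$$-\int a\zeta(\partial_t+V_y\cdot\nabla)\zeta-\int a\zeta_+\,d_y\cdot\nabla\zeta+O(\mathcal E).$$

To estimate the second integral, let $a_r$ be the mollification of $a$ at scale $r$, and put $\beta(y)=\int_0^{\zeta_+(y)}r\,a_r(y)\,dr$. Since $a\in C^{1/2}$,
$$|\beta|\lesssim\zeta^2,\qquad\nabla\beta=a\zeta_+\nabla\zeta+O(|\zeta|^{3/2}).$$
By (6.2) and the Lipschitz bound on $d$,
$$\int a\zeta_+d_y\cdot\nabla\zeta=-\int\beta\operatorname{div}d_y+O(\mathcal E)=O(\mathcal E).$$

Collecting the terms, we obtain
$$\frac{d\mathcal E}{dt}\lesssim\big(1+|\partial_ta+\operatorname{div}(aV_y)|_\infty\big)\mathcal E+\varepsilon .$$
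By (6.1) and Gronwall's lemma, $\mathcal E(t)\lesssim\mathcal E(0)+\varepsilon$. This is (1.7). ∎
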